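\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\K{\mathcal{K}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cP{\mathcal{P}}

\begin{document}

\title[Ropelengths of Knots Are at Most Linear]{The Ropelengths of Knots Are at Most Linear in Their Crossing Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(\K)$ and $Cr(\K)$ denote the ropelength and the crossing number of $\K$. We prove that $L(\K)\le\lambda\, Cr(\K)$, with an absolute constant $\lambda$, for every nontrivial knot and every link without split unknotted components. This order is best possible. The best earlier bound was $O(Cr(\K)\ln^5 Cr(\K))$. The result follows from an embedding theorem: a link diagram with $n$ crossings, or a 4-regular plane graph with $n$ vertices, can be realized in a lattice cube of side $O(n^{1/3})$ without changing its topology. More generally, among the boxes whose shortest side is at least $\ln^2 n$, we determine up to a constant factor those that hold all knots with at most $n$ crossings. The main tool is an efficient lattice embedding of braids whose strands lie in parallel planes. It also gives the bound $L(\K)=O(\alpha(\K)^{3/2})$ in terms of the arc index, in which the exponent is sharp.
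\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A knot tied in a physical strand takes up room. This matters, for instance, for the knotted DNA found in the capsids of bacteriophages \cite{AV}, where both the length of the molecule and the space available to it are limited. One is led to ask how much rope, and how large a container, are needed to tie a knot of given complexity.

\medskip
The \emph{thickness} of a $C^{1,1}$ knot or link is the supremum of the numbers $r$ for which its normal disks of radius $r$ are pairwise disjoint \cite{CKS2,LSDR}.

\begin{definition}
The \emph{ropelength} $L(\K)$ of a knot or link type $\K$ is the infimum of the lengths of the representatives of $\K$ that have thickness one.
\end{definition}

We compare $L(\K)$ with the crossing number $Cr(\K)$. Buck and Simon \cite{BS} proved that $L(\K)$ is at least a constant times $Cr(\K)^{3/4}$, and this order is attained by certain families \cite{CKS1,DE}. Other families need more rope. Prime knots whose ropelength grows linearly with the crossing number were found in \cite{DET}, and Diao \cite{Diao} proved that there is a constant $b_0>0$ with $L(\K)\ge b_0\,Cr(\K)$ for all alternating knots. So no general upper bound can be better than linear.

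\medskip
Quadratic upper bounds appear in \cite{CFM,CKS2,HKNO}, and a bound of order $Cr(\K)^{3/2}$ in \cite{DEY}. Diao, Ernst, Por and Ziegler \cite{DEPZ} then showed that every 4-regular plane graph with $n$ vertices has a topology-preserving lattice embedding in a box of height $O(\ln n)$ and base area $O(n\ln^4n)$. They deduced that $L(\K)=O(Cr(\K)\ln^5Cr(\K))$, and asked whether $L(\K)/Cr(\K)$ is unbounded. Their estimate has remained the best one; see the recent account \cite{Klotz}. Earlier, Cantarella, Kusner and Sullivan \cite{CKS2} had expected that certain $n$-crossing links, modeled on trees of meshes, would need lattice length at least of order $n\ln n$.

\medskip
In this paper we settle the question. We prove that there is an absolute constant $\lambda$ such that
\[
L(\K)\le \lambda\, Cr(\K)
\]
for every nontrivial knot and every link without split unknotted components (Theorem \ref{linear}). In particular the ropelength of an alternating knot is comparable to its crossing number. The knot can moreover be placed in a lattice cube of side $O(Cr(\K)^{1/3})$. Both statements follow from Theorem \ref{main}, which says that any diagram with at most $n$ crossings or vertices can be realized in a lattice box with sides $h\le w\le \ell$, provided that
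\[
h\ge C,\qquad hw\ge C\sqrt n,\qquad hw\ell\ge Cn\Bigl(1+\frac{\ln^2n}{h}\Bigr)
\]
for a suitable absolute constant $C$. When $h\ge\ln^2n$, the last two conditions are also necessary, apart from the value of $C$. We further obtain the sharp bound $L(\K)=O(\alpha(\K)^{3/2})$ in terms of the arc index (Theorem \ref{arc}); the constructions in \cite{CFM,HKNO} give $O(\alpha(\K)^2)$. Our constants are very large, and we do not improve the numerical bounds for knots with few crossings.

\medskip
Like \cite{DEPZ}, we cut the diagram recursively along planar separators and reassemble it in the lattice. This scheme comes from circuit layout \cite{Lei}. Our subdivision is a form of the balanced decomposition trees of Bhatt and Leighton \cite{BL}, and the use of the third dimension to save space in such layouts goes back to Kolmogorov and Barzdin \cite{KB} and to Leighton and Rosenberg \cite{LR}. Those layouts do not control the isotopy class.

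The saving arises as follows. A piece of the diagram with $m$ vertices has $O(\sqrt m)$ edges leaving it. We keep the piece in a cube of side about $m^{1/3}$ and carry these edges in a square cable of side about $m^{1/4}$. If two pieces can be joined in a space comparable to the width of their cables, then the relative cost of a step is $O(m^{-1/12})$, which is summable over the recursion. Two facts make this possible. First, after a suitable redrawing of the diagram, the only braids needed to join two pieces are \emph{layered}, which means that their strands lie in parallel planes. Second, a layered braid on $k$ strands fits in a lattice cube of side $O(\sqrt k)$.

\medskip
Section \ref{sec2} fixes the terminology. In Section \ref{sec3} we subdivide and redraw the diagram. In Section \ref{sec4} we attach a tangle to each piece and show how it is recovered from the tangles of its two halves. Sections \ref{sec5} and \ref{sec6} carry out this recovery in the lattice. Section \ref{sec7} contains the size estimates and the main theorems, and Section \ref{sec8} lists some questions that remain.

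\section{Basic Terminology on Diagrams, Tangles and Layered Braids}\label{sec2}

All curves, motions and isotopies in our constructions are piecewise linear. We think of the $x$-axis as pointing to the right and of the $z$-axis as pointing up. Diagrams are drawn in the $xz$-plane, and at a crossing the strand with the larger $y$-coordinate is said to pass \emph{over} the other.

\begin{definition}
A \emph{diagram} is a 4-regular plane graph $G$, some of whose vertices are marked as crossings and given over/under information. Loops and multiple edges are allowed, and $G$ need not be connected. Separating the two strands at each crossing gives a spatial graph $\Gamma(G)$. A \emph{lattice embedding} of $G$ is a union of edges of the cubic lattice $\Z^3$ that is ambient isotopic to $\Gamma(G)$.
\end{definition}

If every vertex is marked then $\Gamma(G)$ is a link, and if none is marked then it is the plane graph itself. As in \cite{DEPZ}, an unmarked vertex carries a small disk containing the initial arcs of its four edges, and all isotopies carry these disks along. In a lattice embedding, the four edges at such a vertex are to be coplanar, with the disk in their plane.

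\subsection{Motions and braids.}
A \emph{configuration} is a finite subset of the $xy$-plane. Its points are always ordered lexicographically:
\[
(x,y)<(x',y')\quad\text{if}\quad x<x',\ \text{ or }\ x=x'\text{ and }y<y'.
\]
The word \emph{order} will refer to this order. A \emph{row} is a line $y=\text{const}$ and a \emph{column} is a line $x=\text{const}$. The set of $k$-tuples with $P_1<\dots<P_k$ is convex. Hence any configuration can be moved along straight lines, without changing its order, to the standard configuration $(1,0),\dots,(k,0)$.

A \emph{motion} of $k$ points is always assumed to be free of collisions. It determines a $k$-strand braid, obtained by using time as the $z$-coordinate and attaching the straight-line motions from and to the standard configuration. By convexity, the concatenation of motions corresponds to the product of braids, and a motion during which the order never changes gives the trivial braid.

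\begin{definition}
A braid is \emph{layered} if it is the braid of a motion in which every point keeps its $y$-coordinate.
\end{definition}

An \emph{$x$-slide} is a motion between two configurations in $\Z^2$ in which every point moves along its row at constant (possibly zero) speed. A \emph{$y$-slide} is defined in the same way with columns. The \emph{length} of a slide is the largest distance traveled by a point. A \emph{ranking} of $k$ moving points is a numbering of them by $1,\dots,k$, which need have nothing to do with their order.

\begin{definition}
A slide is \emph{compatible} with a ranking if, whenever the order of two points at its end differs from their order at its beginning, the point of higher rank has the larger $y$-coordinate.
\end{definition}

A $y$-slide cannot change the order, so it is always compatible. A compatible slide stays compatible if it is run backwards or if some of the points are deleted.

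\begin{lemma}\label{unique}
The strands of a layered braid $\beta$ can be ranked so that the following holds. If a sequence of compatible slides begins and ends with the ranks in the same order as $\beta$ does, then its braid is $\beta$.
\end{lemma}

\begin{proof}
Take a motion for $\beta$ with constant $y$-coordinates, and rank the points by these coordinates, breaking ties arbitrarily. Given a sequence of slides as in the statement, choose $\epsilon>0$ so small that $\bar x=x+\epsilon y$ is strictly increasing on each of the finitely many configurations at which one of the slides, or the motion for $\beta$, begins or ends. Use $(\bar x,y)$ as coordinates.

In both motions, whenever two points have the same $\bar x$-coordinate, the one of higher rank has the larger $y$-coordinate. For $\beta$ this holds by the choice of the ranking. In a slide, the difference of two $\bar x$-coordinates is an affine function of time, so it vanishes only if the two points change their order, and then compatibility applies. In the straight-line motions from and to the standard configuration no two $\bar x$-coordinates agree.

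We may therefore deform the $y$-coordinate of each strand linearly into its rank, keeping $\bar x$ fixed, without causing a collision. Each strand then lies in a plane of its own, where it can be straightened. The two motions give the same result, and their endpoints have been moved in the same way. Hence their braids are equal.
\end{proof}

\subsection{Tangles.}
A \emph{tangle} is a compact spatial graph in a half-space $z\le t$, possibly with closed components, which meets the \emph{top plane} $z=t$ exactly in its vertices of degree one. These are its \emph{ends}, and they form a configuration. The \emph{type} of a tangle is obtained by attaching the straight-line motion of its ends to the standard configuration and taking the result up to vertical translation and isotopy fixing the top plane. We write $T\simeq T'$ if the types agree. We use three operations on types.

\smallskip\noindent
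(i) $T\otimes T'$ is obtained by placing $T'$ to the right of $T$, so that a plane $x=\text{const}$ separates them.

\smallskip\noindent
(ii) $\beta T$ is obtained by placing the braid $\beta$ on top of $T$. If an isotopy of the half-space carries $T$ to $T'$, and the motion of the ends has braid $\beta$, then $T'\simeq\beta T$. In particular the type is unchanged if the order of the ends never changes.

\smallskip\noindent
(iii) $\kappa_rT$ is obtained by joining the last $2r$ ends of $T$ in consecutive pairs, using straight segments in the top plane, and prolonging the other ends upwards. Each segment consists of points that lie between its two endpoints in the order. So the segments miss each other and the remaining ends, and they continue to do so during any motion that preserves the order. Thus $\kappa_r$ is well defined on types.

\section{Balanced Subdivisions of Knot Diagrams}\label{sec3}

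The only outside result needed for our embedding theorem is the planar separator theorem.

\begin{theorem}[Lipton and Tarjan \cite{LT}]\label{LT}
The vertices of a planar graph with $m$ vertices can be partitioned into sets $V_0,V_1,V_2$ such that $|V_0|\le2\sqrt{2m}$, $|V_1|,|V_2|\le 2m/3$, and no edge joins $V_1$ to $V_2$.
\end{theorem}

The next two lemmas are of a standard kind (compare \cite{BL}), and we include their short proofs.

\begin{lemma}\label{cutwidth}
The vertices of a planar multigraph with $m$ vertices and maximum degree at most $4$ can be listed so that at most $62\sqrt m$ edges join any initial segment of the list to its complement.
\end{lemma}

\begin{proof}
Apply Theorem \ref{LT}. List $V_1$, then $V_2$, each according to the induction hypothesis, and then $V_0$. An initial segment splits at most one of $V_1$ and $V_2$. So the number of edges leaving it is at most $62\sqrt{2m/3}+8\sqrt{2m}\le62\sqrt m$.
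\end{proof}

Let $G$ be a diagram with at most $2^J$ vertices. Add isolated \emph{dummy} vertices, which will not be drawn, so that the vertex set $V$ has exactly $2^J$ elements. For $S\subset V$, let $G[S]$ be the induced subgraph and let $k(S)$ be the number of edges with exactly one endpoint in $S$. All degrees are even, so $k(S)$ is even.

\begin{lemma}\label{blocks}
There are partitions $\cP_0,\dots,\cP_J$ of $V$ such that every block $S\in\cP_j$ satisfies
\[
|S|=2^j,\qquad k(S)\le 2^{10}\,2^{j/2},
\]
and, if $j\ge1$, is the union of two blocks of $\cP_{j-1}$.
\end{lemma}

\begin{proof}
Start with $\cP_J=\{V\}$. Suppose that $|S|=m=2^j\ge2$ and $k(S)\le2^{10}\sqrt m$. List the vertices of $G[S]$ as in Lemma \ref{cutwidth}. For $0\le i\le m/2$, let $W_i$ consist of the vertices in positions $i+1,\dots,i+m/2$. At most $124\sqrt m$ edges join $W_i$ to $S\setminus W_i$.

Let $f(i)$ be the number of edges from $W_i$ to $V\setminus S$. Then $f(0)+f(m/2)=k(S)$ and $|f(i+1)-f(i)|\le4$. Hence $|f(i)-k(S)/2|\le2$ for some $i$. For this $i$, both $k(W_i)$ and $k(S\setminus W_i)$ are at most
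\[
2^9\sqrt m+2+124\sqrt m\le 638\sqrt m\le2^{10}\sqrt{m/2}.
\]
We take $W_i$ and $S\setminus W_i$ as blocks of $\cP_{j-1}$.
\end{proof}

Fix these partitions, and let $G_j$ be the union of the graphs $G[S]$ with $S\in\cP_j$. Then $G_0\subset G_1\subset\dots\subset G_J=G$. A block may be highly disconnected, and its components may be nested in a complicated way. We deal with this by redrawing the diagram, once and for all levels.

\begin{definition}
A diagram is in \emph{two-page position} if its vertices lie in $z<0$ and each edge crosses the $x$-axis at exactly two points, between which it runs along the two upper sides of an isosceles right triangle. These points are called \emph{feet}, and the arc between them is the \emph{arch} of the edge. The part of the diagram in $z\le0$ then consists of disjoint \emph{stars}, each joining a vertex to four feet. Two disjoint subgraphs \emph{alternate} if there are feet $f<g<f'<g'$ such that $f,f'$ belong to vertices of one subgraph and $g,g'$ to vertices of the other.
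\end{definition}

\begin{lemma}\label{twopage}
Without changing the isotopy class of $\Gamma(G)$, the diagram $G$ can be redrawn in two-page position so that, for every $j$, no two components of $G_j$ alternate.
\end{lemma}

\begin{proof}
We ignore the dummy vertices. The components of $G$ can be lifted to different values of $y$ and moved apart, so they may be treated separately and drawn over disjoint intervals of the $x$-axis. Assume then that $G$ is connected.

Choose a maximal forest in $G_0$, extend it to a maximal forest in $G_1$, and so on. This produces a spanning tree $F$ of $G$ such that every component of every $G_j$ is spanned by a subtree of $F$.

Regard $G$ as drawn on the sphere, and let the disk $N$ be a thin regular neighborhood of $F$. Each edge outside $F$ crosses $\partial N$ twice. For each edge $e$ of $F$, choose a short arc $\delta_e$ that cuts across $N$ and meets $G$ only at the midpoint of $e$. Push this midpoint along $\delta_e$ until it has just left $N$, dragging a short piece of $e$ with it. Now every edge crosses $\partial N$ twice, and $G\cap N$ consists of disjoint stars which miss all the arcs $\delta_e$.

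Two disjoint subtrees of $F$ lie in different components of $F-e$ for some edge $e$. Their stars then lie on different sides of $\delta_e$, so their feet lie in complementary arcs of $\partial N$.

Finally, apply an orientation-preserving homeomorphism of the sphere that takes a point of $\partial N\setminus G$ to infinity and $N$ to the lower half-plane. The remaining parts of the edges become disjoint arcs in the upper half-plane, which can be isotoped to arches. These changes preserve the isotopy class of $\Gamma(G)$ in $S^3$, and hence in $\R^3$. Feet that lay in complementary arcs of $\partial N$ do not alternate on the $x$-axis.
\end{proof}

\section{The Verification of Topology Preservation}\label{sec4}

From now on $G$ is drawn as in Lemma \ref{twopage}. Fix a height $t$ above all the arches.

\begin{definition}
For a subgraph $H$ of $G$, consider the tangle diagram that consists of the stars of the vertices of $H$ (with their markings), the arches of the edges of $H$, and a vertical segment up to $z=t$ from every foot of these stars that is not on one of these arches. The vertical segments are called \emph{legs}, and they pass over all arches that they meet. Let $T(H)$ be the type of a tangle with this diagram. For $S\subset V$ we write $T(S)=T(G[S])$.
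\end{definition}

The ends have distinct $x$-coordinates, so the type is determined by the diagram. The tangle $T(S)$ has $k(S)$ ends, and $T(V)$ is $\Gamma(G)$. The following proposition contains all the topology needed to reassemble $G$.

\begin{proposition}\label{recover}
Let $S\in\cP_j$ be the union of the blocks $S_1,S_2\in\cP_{j-1}$, and let $r$ be the number of edges between $S_1$ and $S_2$. Then there are layered braids $\beta_1$ and $\beta_2$ such that
\[
T(S)\simeq\kappa_r\,\beta_2\,\beta_1\bigl(T(S_1)\otimes T(S_2)\bigr).
\]
\end{proposition}

\begin{proof}
Let $H=G[S_1]\cup G[S_2]$. Thus $H$ is $G[S]$ without the edges $e_1,\dots,e_r$ between $S_1$ and $S_2$.

\medskip\noindent
(1) \emph{There is a layered braid $\beta_1$ with $T(H)\simeq\beta_1(T(S_1)\otimes T(S_2))$.}

Let $H_1,H_2,\dots$ be the components of $H$ other than dummy vertices, numbered in the order of their leftmost feet. They are components of $G_{j-1}$, so no two alternate. If $i<i'$, then no leg of $H_i$ meets an arch of $H_{i'}$. Indeed, the foot $f'$ of such a leg would lie between two feet $g<g'$ of $H_{i'}$, and the leftmost foot $f$ of $H_i$ would give $f<g<f'<g'$. Every crossing between different components is a crossing of a leg over an arch. So at each such crossing the component with the larger index passes over.

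We can therefore realize $T(H)$ with the part belonging to $H_i$ in the slab $|y-i|<1/3$, for every $i$. The parts belonging to the components of $G[S_1]$ form a tangle of type $T(S_1)$, and the others form a tangle of type $T(S_2)$. Translate the latter parts far to the right. Since the slabs are disjoint, this extends to an isotopy of the half-space, and it ends with $T(S_1)\otimes T(S_2)$. No end changes its $y$-coordinate. The reversed motion of the ends gives $\beta_1$.

\medskip\noindent
(2) \emph{There is a layered braid $\beta_2$ with $T(S)\simeq\kappa_r\beta_2T(H)$.}

We use another realization $T'$ of $T(H)$. Put the stars and arches in the slab $|y|<1/2$, with the feet on the $x$-axis. Let the leg at a foot $(x,0,0)$ run straight to $(x,d,0)$ and then straight up to $(x,d,t)$. Here $d=i$ for the two feet of $e_i$, and $d=r+1$ for all other legs. Join the two ends with $y=i$ by a straight segment $\sigma_i$, for $1\le i\le r$, and prolong the other ends upwards. Call the result $T''$.

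The half-plane $y=i$, $z>0$ meets $T''$ only in $\sigma_i$ and the two vertical segments below its endpoints. Within this half-plane, deform this arc into a copy of the arch of $e_i$. The arches of $G$ are disjoint in projection, and the remaining legs, which rise in the plane $y=r+1$, pass over all of them. So the projection is now the diagram of $T(S)$, and $T''\simeq T(S)$.

On the other hand, choose $x_0$ to the right of all the feet. For each $i\le r$, move the two ends of $T'$ with $y=i$ along their row to $x=x_0+2i$ and $x=x_0+2i+1$, keeping the other ends fixed. The braid $\beta_2$ of this motion is layered. The motion extends to an isotopy of the half-space that preserves $y$. It carries $T'$ to a tangle of type $\beta_2T(H)$, and it carries the $\sigma_i$ to the straight segments that join the last $2r$ ends in consecutive pairs. Hence $T''\simeq\kappa_r\beta_2T(H)$.
\end{proof}

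\section{Lattice Embeddings of Layered Braids}\label{sec5}

Throughout this section and the next, $p$ and $q$ are powers of two (possibly $1$). Put
\[
A(p,q)=\{(2u,2v):\ u,v\in\Z,\ 0\le u<p,\ 0\le v<q\}.
\]
We first show that the points of this array can be sorted by compatible slides.

\begin{lemma}\label{sort}
There is a ranking $\rho$ of $A(p,q)$, depending only on $p$ and $q$, with the following property. Whatever ranks the points of $A(p,q)$ are given, a sequence of compatible slides takes each point to the position where $\rho$ has its rank. The slides stay in $[0,2p)\times[0,2q)$, and their total length is at most $28(p+q)$.
\end{lemma}

\begin{proof}
We may assume that $pq>1$. Call the $pq/2$ points of smallest rank \emph{low}, and the others \emph{high}. Divide the array into a first and a second half, by halving its longer side. If $p\ge q$, the first half is given by $u<p/2$. If $p<q$, it is given by $v<q/2$. Assign to the low points the positions in the first half, preserving their order, and to the high points the positions in the second half, preserving their order.

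Let a point start at $(2u,2v)$ and be assigned the position $(2u',2v')$. Put $\chi=0$ if it is low and $\chi=1$ if it is high. We move all the points by seven slides, as follows:
\begin{align*}
(2u,\,2v)&\xrightarrow{\ 1\ }(2u,\ q+v)
\xrightarrow{\ 2\ }(2u+1-\chi,\ q+v)
\xrightarrow{\ 3\ }(2u+1-\chi,\ \chi q+v)\\
&\xrightarrow{\ 4\ }(u+u',\ \chi q+v)
\xrightarrow{\ 5\ }(u+u',\ \chi q+v')\\
&\xrightarrow{\ 6\ }(2u',\ \chi q+v')
\xrightarrow{\ 7\ }(2u',\,2v').
\end{align*}
The odd steps are parallel to the $y$-axis and the even steps to the $x$-axis. All positions lie in $[0,2p)\times[0,2q)$. We must check that there are no collisions and that the steps are compatible.

Consider first two points with the same $\chi$, and suppose that $(u_1,v_1)<(u_2,v_2)$. Then $(u_1',v_1')<(u_2',v_2')$, so $u_1\le u_2$ and $u_1'\le u_2'$. It follows that either $u_1+u_1'<u_2+u_2'$, or else $u_1=u_2$, $u_1'=u_2'$, $v_1<v_2$ and $v_1'<v_2'$. Hence the first point precedes the second in each of the eight configurations displayed, and by convexity at all times.

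Now consider a low point and a high point. Step 1 preserves their order. In step 2 the low point moves one unit to the right. This causes no collision, and it changes their order only if the two started in the same column and the high point has the larger $y$-coordinate. In step 3 they are in columns of different parity. During steps 4, 5 and 6 the low point has $y<q$ and the high point has $y\ge q$. In step 7 they can share a column only if the array was divided by the condition $v<q/2$. In that case the low point has the smaller $y$-coordinate at both ends of the step. So the seven steps are compatible slides. We call them a \emph{round}. Its total length is at most $14\max(p,q)$.

Each half is a translate of $A(p/2,q)$ or of $A(p,q/2)$, and occupies the corresponding half of the rectangle $[0,2p)\times[0,2q)$. Perform a round in both halves simultaneously, then in all four quarters, and so on, until every part is a single point. Two points that have been sent to different halves of some part stay in the disjoint rectangles of those halves. If these rectangles are separated by a line $x=\text{const}$, the order of the two points never changes again. If they are separated by a line $y=\text{const}$, the point of higher rank always has the larger $y$-coordinate. So the simultaneous rounds also consist of compatible slides.

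The final position of a point depends only on its rank, and this defines $\rho$. A round on parts of size $p'\times q'$ has total length at most $14\max(p',q')$, and it lowers $p'+q'$ by $\max(p',q')/2$. Hence all rounds together have length at most $28(p+q)$.
\end{proof}

Let $Q(p,q)=2A(p,q)$. This is an array of $pq$ points with spacing $4$.

\begin{proposition}\label{braid}
Let $\beta$ be a layered braid on $k$ strands, and let $E$ and $E'$ be $k$-element subsets of $Q(p,q)$. Then $\beta$ is realized by $k$ disjoint lattice paths in the box
\[
[0,4p)\times[0,4q)\times[0,\,113(p+q)],
\]
which run from $E$ in the bottom face to $E'$ in the top face and meet these faces only at their endpoints.
\end{proposition}

\begin{proof}
Rank the strands of $\beta$ as in Lemma \ref{unique}. Rank the points of $\frac12E$ in the order in which these strands begin, and those of $\frac12E'$ in the order in which they end. Extend both rankings to $A(p,q)$ arbitrarily, using the ranks $k+1,\dots,pq$. By Lemma \ref{sort} we can pass from the first ranking to $\rho$ and then, running backwards, from $\rho$ to the second ranking. Delete the extra points. We obtain compatible slides from $\frac12E$ to $\frac12E'$ of total length at most $56(p+q)$, and their braid is $\beta$ by Lemma \ref{unique}.

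Double all coordinates. The total length is now at most $112(p+q)$, and every slide begins and ends at points with even coordinates. We realize such a slide, of length $D$, by lattice paths of height $D$. Say that it is an $x$-slide. For a point that moves from $x$ to $x'$, and for $\tau=0,\dots,D$, let $x(\tau)$ be the point of $[x-\tau,x+\tau]$ nearest to $x'$. For $\tau=1,\dots,D$, its path rises one unit to level $\tau$ and then moves along its row from $x(\tau-1)$ to $x(\tau)$, which takes at most one lattice edge.

The number $x(\tau)$ is nondecreasing in $x$ and in $x'$, and it increases by $2$ if both are increased by $2$. So for two points in the same row, the one on the right is at least $2$ ahead of the other for every $\tau$. In any one level their paths are therefore at distance at least $1$. Thus the paths are disjoint. The paths of one row lie in a vertical plane, in which they can be straightened, so they have the same braid as the slide.

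Stack these pieces, and fill the remaining height, which is at least $1$, with vertical edges.
\end{proof}

\section{Lattice Embeddings of Tangles via Re-connection}\label{sec6}

\begin{definition}
Let $a,b,c$ be positive integers. An \emph{$(a,b,c)$-model} of a tangle type $T$ is a lattice tangle of type $T$ in $[0,a)\times[0,b)\times[0,c]$ with top plane $z=c$. It has \emph{port} $(p,q)$ if its ends lie in $Q(p,q)\times\{c\}$.
\end{definition}

Any of $a,b,c,p,q$ can be increased, where an increase of $c$ is achieved by prolonging the ends. The next proposition allows two models to be joined in any of the three coordinate directions.

\begin{proposition}\label{join}
Suppose that $p\ge q$ and $b\ge4q$, and that $T_1$ and $T_2$ have $(a,b,c)$-models with port $(p,q)$. Let $T=\kappa_r\beta_2\beta_1(T_1\otimes T_2)$, where $\beta_1$ and $\beta_2$ are layered, and suppose that the number $k$ of ends of $T$ is even and at most $pq$. Then, for each permutation $(\xi,\eta,\zeta)$ of $(2,1,1)$, the tangle $T$ has a
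\[
(\xi a+8p,\ \eta b,\ \zeta c+700p)\text{-model}
\]
with port $(p,q)$.
\end{proposition}

\begin{proof}
(1) Keep the first model in place, and translate the second by
\[
(a+4p,0,0),\qquad(4p,b,0)\qquad\text{or}\qquad(4p,0,c+1),
\]
according as $\xi$, $\eta$ or $\zeta$ equals $2$. In the third case, prolong the ends of the first model up to the top plane of the second. The ends of the first model and their prolongations lie in $x<4p$, while the second model lies in $x\ge4p$. So the two tangles are disjoint. In all three cases the second can be translated arbitrarily far to the right without meeting the first and without changing the order of the ends. Their union therefore has type $T_1\otimes T_2$.

\medskip\noindent
(2) Next we prolong all ends upwards, and bring those of the second model into $Q(p,q)+(4p,0)$. In the third case they are already there. In the first case we shift their columns by $-a$ in the $x$-direction, one column in each new level, beginning with the leftmost. In the second case we shift their rows by $-b$ in the $y$-direction, one row in each new level, beginning with the row of least $y$. There are no collisions, and the order of the ends never changes. This uses at most $p$ levels. After one more vertical step we have a $(\xi a+4p,\ \eta b,\ \zeta c+p+1)$-model of $T_1\otimes T_2$ with port $(2p,q)$.

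\medskip\noindent
(3) This model has $k+2r$ ends. Let $E'$ consist of the first $k+2r$ points of $Q(2p,q)$. Using Proposition \ref{braid} twice, place $\beta_1$ and then $\beta_2$ on top of the model, each ending at $E'$. These braids lie over $[0,8p)\times[0,4q)$, and their combined height is $226(2p+q)\le678p$.

\medskip\noindent
(4) Join the last $2r$ ends in consecutive pairs by straight segments. If $q\ge2$, each pair lies in one column, because $k$ and $q$ are even. If $q=1$, all the ends lie in one row. So the segments are lattice paths. Prolong the first $k$ ends by one unit. They lie in $Q(p,q)$ since $k\le pq$. The result has type $T$, and its height is at most $\zeta c+679p+2\le\zeta c+700p$.
\end{proof}

\section{Embedding Length Analysis}\label{sec7}

By an $h\times w\times\ell$ \emph{box} we mean a box with $h$, $w$ and $\ell$ lattice points along its three sides. We can now state our embedding theorem.

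\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $n$ and $h\le w\le\ell$ be positive integers such that
\[
h\ge C,\qquad hw\ge C\sqrt n,\qquad hw\ell\ge Cn\Bigl(1+\frac{\ln^2n}{h}\Bigr).
\]
Then every diagram with at most $n$ vertices has a lattice embedding in an $h\times w\times\ell$ box. In particular, it has one in a cube with $\lceil Cn^{1/3}\rceil$ lattice points along each side.
\end{theorem}

We first fix the constants. For a single vertex $v$, the tangle $T(\{v\})$ is empty if $v$ is a dummy vertex. Otherwise it consists of one star together with at most two arches and at most four legs. Only finitely many types arise in this way. So there is an absolute integer $s\ge16$ such that each of them has an $(s,s,s)$-model with port $(4,1)$. Put
\[
M=s+700\cdot2^{18}.
\]

\begin{lemma}\label{dyadic}
Let $J\ge0$ be an integer, and let $Y\le X\le Z$ be powers of two such that
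\[
XY\ge2^{J/2}\qquad\text{and}\qquad\Lambda:=2^{-J}XYZ\ge\max(1,J^2/Y).
\]
Then every diagram $G$ with at most $2^J$ vertices has a lattice embedding in $[0,MX)\times[0,MY)\times[0,MZ)$.
\end{lemma}

\begin{proof}
(1) \emph{The shapes of the boxes.} Let $(X_J,Y_J,Z_J)=(X,Y,Z)$. For $j=J,\dots,1$, obtain $(X_{j-1},Y_{j-1},Z_{j-1})$ from $(X_j,Y_j,Z_j)$ by halving a largest entry, chosen so that the inequalities $Y_{j-1}\le X_{j-1}\le Z_{j-1}$ hold. Then $X_jY_jZ_j=2^j\Lambda$. Since $\Lambda\ge1$, all entries are positive integers, and they are powers of two. As $Z_j$ is the largest entry and $Y_j\le Y$, we have
\begin{equation}\label{eqZ}
Z_j\ge2^{j/3},\qquad Z_j\ge(2^j\Lambda/Y)^{1/2}.
\end{equation}
An entry is halved only when it is a largest one. Hence
\begin{equation}\label{eqXY}
X_j=X\ \text{ or }\ X_j\ge Z_j/2,\qquad\text{and}\qquad Y_j=Y\ \text{ or }\ Y_j\ge Z_j/2.
\end{equation}

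\medskip\noindent
(2) \emph{The ports.} Put
\[
q_j=\min\bigl(Y,2^{\lfloor j/4\rfloor}\bigr),\qquad p_j=2^{11+\lfloor j/2\rfloor}/q_j.
\]
These are powers of two with $p_j\ge q_j$. Both sequences are nondecreasing, because $q_j$ can exceed $q_{j-1}$ only by a factor of $2$, and only when $4$ divides $j$. Moreover
\begin{equation}\label{eqp}
p_jq_j\ge2^{10}2^{j/2},\qquad p_j\le2^{12}\bigl(2^{j/4}+2^{j/2}/Y\bigr).
\end{equation}
By \eqref{eqZ} and \eqref{eqXY} we also have $q_j\le2Y_j$. So $4q_j\le16Y_{j-1}\le sY_{j-1}$ for $j\ge1$.

\medskip\noindent
(3) \emph{The total relative cost.} Let $1\le j\le J$. If $X_j=X$, we use $XY\ge2^{J/2}$ and $X\ge(XY)^{1/2}\ge2^{J/4}$ in \eqref{eqp} to get
\[
2^{-12}\,p_j/X_j\le2^{(j-J)/4}+2^{(j-J)/2}.
\]
Otherwise $X_j\ge Z_j/2$, and \eqref{eqZ} and \eqref{eqp} give
\[
2^{-12}\,p_j/X_j\le2\cdot2^{-j/12}+2(\Lambda Y)^{-1/2}\le2\cdot2^{-j/12}+2/J.
\]
Summing the geometric series, we find that
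\[
\sum_{j=1}^J\frac{p_j}{X_j}\le2^{12}(7+4+34+2)<2^{18}.
\]
Therefore the numbers $M_j=s+700\sum_{i=1}^jp_i/X_i$ are at most $M$.

\medskip\noindent
(4) \emph{The induction.} Subdivide and redraw $G$ as in Section \ref{sec3}. We claim that, for every $S\in\cP_j$, the tangle $T(S)$ has an $(M_jX_j,\ sY_j,\ M_jZ_j)$-model with port $(p_j,q_j)$. These dimensions are integers, since $X_i$ divides $X_j$ and $Z_j$ for $i\le j$. For $j=0$ the claim holds by the choice of $s$.

Let $j\ge1$, and let $S$ be the union of $S_1,S_2\in\cP_{j-1}$. The models of $T(S_1)$ and $T(S_2)$ given by the induction hypothesis also have port $(p_j,q_j)$. The number $k(S)$ is even, and it is at most $p_jq_j$ by Lemma \ref{blocks} and \eqref{eqp}. By Proposition \ref{recover} and part (2), we may apply Proposition \ref{join} with $(p,q)=(p_j,q_j)$ and
\[
(\xi,\eta,\zeta)=(X_j/X_{j-1},\ Y_j/Y_{j-1},\ Z_j/Z_{j-1}).
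\]
It gives a model of $T(S)$ with dimensions
\[
(M_{j-1}X_j+8p_j,\ \ sY_j,\ \ M_{j-1}Z_j+700p_j).
\]
Since $M_j=M_{j-1}+700p_j/X_j$ and $Z_j\ge X_j$, the claim follows.

For $j=J$ we obtain a model of $T(V)$. It has no ends, so it misses its top plane, and it is a lattice embedding of $G$ in the required box.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $C=288M^4$ and $J=\lceil\log_2n\rceil$, so that $2^J<2n$ and $J\le3\ln n$. Let $Y$, $X$ and $Z$ be the largest powers of two not exceeding $h/M$, $w/M$ and $\ell/M$, respectively. Then $XY\ge hw/(4M^2)\ge\sqrt{2n}\ge2^{J/2}$. Also
\[
2^{-J}XYZ\ge\frac{hw\ell}{16M^3n}\ge18M\Bigl(1+\frac{\ln^2n}{h}\Bigr)\ge\max(1,J^2/Y),
\]
because $Y\ge h/(2M)$. So Lemma \ref{dyadic} applies. Finally, since $\ln^2n\le5n^{1/3}$, the three hypotheses of the theorem hold for $h=w=\ell=\lceil Cn^{1/3}\rceil$.
\end{proof}

To pass to ropelength, double a lattice link in size and round each corner with a quarter circle of radius $1$. The result has thickness at least $1$. So the ropelength of a link is at most twice the number of edges in any lattice representative, as is well known \cite{CKS2,DEPZ}. This number of edges equals the number of lattice points on the link.

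\begin{theorem}\label{linear}
There is an absolute constant $\lambda$ such that
\[
L(\K)\le\lambda\,Cr(\K)
\]
whenever $\K$ is a nontrivial knot or a link without split unknotted components. For an arbitrary link with $\mu$ split unknotted components, $L(\K)\le\lambda\,(Cr(\K)+\mu)$.
\end{theorem}

\begin{proof}
Take a projection of $\K$ with $Cr(\K)$ crossings. It has at most $\mu$ circles without crossings, and we add a kink to each of them. This gives a diagram with at most $n=Cr(\K)+\mu$ vertices. By Theorem \ref{main}, it has a lattice embedding in a cube with at most $8C^3n$ lattice points. So we may take $\lambda=16C^3$.
\end{proof}

The term $\mu$ cannot be omitted, since unlinks have crossing number zero. Combining Theorem \ref{linear} with Diao's lower bound \cite{Diao} gives the following.

\begin{corollary}
Every nontrivial alternating knot $\K$ satisfies
\[
b_0\,Cr(\K)\le L(\K)\le\lambda\,Cr(\K).
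\]
\end{corollary}

\begin{remark}\label{sharp}
Suppose that an $h\times w\times\ell$ box, with $h\le w\le\ell$, holds a lattice representative of every knot with at most $n$ crossings, where $n\ge3$. Some alternating $(2,m)$ torus knot has crossing number $n-1$ or $n$. So \cite{Diao} gives $2hw\ell\ge b_0(n-1)$.

Next let $m=\lfloor\sqrt{n+1}\rfloor$. The $(m,m+1)$ torus knot has a diagram with $m^2-1\le n$ crossings. Its trunk is $2m$ \cite[Remark 1.2]{Oz} (see also \cite{BO}). This means that, for any representative and any generic linear height function, some level plane meets the knot in at least $2m$ points. Take planes almost perpendicular to the longest side of the box. Such a plane meets each of the $hw$ lattice lines parallel to that side once. The other lattice edges that it meets in the box lie in a single cross-section, which has fewer than $2hw$ edges. Hence $3hw\ge2m$.

Thus $hw\ell$ must be at least of order $n$, and $hw$ at least of order $\sqrt n$. For $h\ge\ln^2n$, these are the last two conditions of Theorem \ref{main}, up to the value of the constant. In particular the side of the cube in that theorem is of optimal order.
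\end{remark}

Proposition \ref{braid} also gives a bound in terms of the arc index $\alpha(\K)$. Recall that $\alpha(\K)$ is the least size of a grid diagram of $\K$ \cite{Cro}. A grid diagram of size $\alpha$ is a set of $2\alpha$ points in an $\alpha\times\alpha$ grid, two in each row and two in each column. The link is obtained by joining the two points of each row and of each column, with the column segments passing above the row segments.

\begin{theorem}\label{arc}
There is an absolute constant $\lambda'$ such that $L(\K)\le\lambda'\alpha(\K)^{3/2}$ for every knot or link $\K$. The exponent $3/2$ cannot be lowered.
\end{theorem}

\begin{proof}
Place a grid diagram of size $\alpha=\alpha(\K)$ in the $xy$-plane. Leave its row segments in $z=0$, raise its column segments to $z=1$, and connect them by $2\alpha$ vertical segments. The column segments join the upper endpoints in pairs that are consecutive in the order. Translate each row segment along its row until the projections of these segments to the $x$-axis are disjoint, letting the vertical segments follow within their planes $y=\text{const}$. The row segments now join the lower endpoints in consecutive pairs as well. So $\K$ is obtained from a layered braid on $2\alpha$ strands by joining consecutive pairs at the top and at the bottom.

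Let $p$ be the least power of two with $p^2\ge2\alpha$, so that $2\le p<2\sqrt{2\alpha}$. Apply Proposition \ref{braid} with $q=p$, taking both $E$ and $E'$ to be the first $2\alpha$ points of $Q(p,p)$. Each pair to be joined lies in one column, so the closing segments are lattice paths. The resulting lattice link has type $\K$ and lies in a box with $16p^2(226p+1)=O(\alpha^{3/2})$ lattice points.

For sharpness, the $(m,m+1)$ torus knot has a grid diagram of size $2m+1$, and its crossing number is $m^2-1$ \cite{Mur}. By \cite{BS} its ropelength is at least a constant times $(m^2-1)^{3/4}$.
\end{proof}

\section{Some open questions}\label{sec8}

Theorem \ref{linear} answers the questions left open at the end of \cite{DEPZ}: the ratio $L(\K)/Cr(\K)$ is bounded, and no logarithmic factor is needed. We have made no attempt to keep $\lambda$ small, and the value that the proof yields is far beyond the ratios seen in computations (see \cite{Klotz}).

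\begin{question}
What is the upper limit of $L(\K)/Cr(\K)$, taken over knots with $Cr(\K)\to\infty$?
\end{question}

For boxes thinner than $\ln^2n$, there is a gap between Theorem \ref{main} and Remark \ref{sharp}. When $h$ is a large constant, the theorem requires a base of area $O(n\ln^2n)$. This is the order that Leiserson \cite{Lei} obtained for layouts of planar graphs with no condition on the topology, and some planar graphs need area of order $n\ln n$ \cite{Leighton}. We do not know whether knots need any logarithmic factor here.

\begin{question}
Is there a constant $h$ such that every knot with at most $n$ crossings has a lattice representative in an $h\times w\times\ell$ box with $w\ell=O(n)$?
\end{question}

\end{document}
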